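\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\bb}{\mathfrak b}
\newcommand{\bh}{\hat{\mathfrak b}}
\newcommand{\be}{\beta}
\newcommand{\sg}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\hh}{\mathfrak h}
\newcommand{\z}{\mathsf z}
\newcommand{\rev}{\overleftarrow}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE\bf On energy bounds and the convergence of multi-point form factor expansions in the quantum Sinh-Gordon model in 1+1 dimensions}
\end{center}
\begin{center}
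Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove polynomial energy bounds for the exponential fields of the Sinh-Gordon bootstrap and for their descendants. It follows that the form factor expansions of their $k$-point functions converge as tempered distributions, for every $k$ and every coupling, and that these fields satisfy the Wightman axioms. For two-point functions, we double the known decay exponent of the $N$-particle term and extend the bound to time-like separations.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The background of the problem}

An integrable quantum field theory in 1+1 dimensions can be specified by its $S$-matrix. The bootstrap program \cite{KW,Sm} then determines the matrix elements of local operators, the form factors, from a system of functional equations. The Sinh-Gordon model has one particle and no bound state, which makes it the first test of this scheme. Its form factors are known in closed form through the free field construction of Lukyanov and Brazhnikov--Lukyanov \cite{Lu,BrL}, or equivalently the $\mc K$-transform of Babujian--Karowski \cite{BK}. Feigin and Lashkevich \cite{FL} treated the descendant operators. Correlation functions are obtained by inserting complete sets of states between the operators. They are therefore series of multiple integrals, and the program produces a quantum field theory only if these series converge.

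\subsection{Earlier work on convergence}

Kozlowski \cite{Koz} proved convergence for two-point functions at space-like separation. He bounded the $N$-particle term by
\begin{equation}\label{old}
\exp\Big[-\frac{3\pi^4\bb\bh\,N^2}{4(\ln N)^3}\Big(1+O\Big(\frac1{\ln N}\Big)\Big)\Big],
\end{equation}
where $\bb\in(0,\frac12)$ encodes the coupling and $\bh=\frac12-\bb$. This bound is not uniform at short distances, so it does not show that the sum is a tempered distribution. Kozlowski and Simon computed the terms of the multi-point expansions \cite{KS1} and derived the Wightman axioms from a convergence conjecture \cite{KS2}. They list as open the convergence of time-like two-point functions and of $k$-point functions with $k\ge3$.

A second approach, due to Schroer, Lechner and Buchholz--Lechner \cite{Sch,Le1,BuL,Le2}, starts from fields localised in wedges. Bostelmann and Cadamuro related it to the form factor equations \cite{BC1} and constructed point-like fields in the Ising case $S=-1$ \cite{BC2}.

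\subsection{The main results}

We set the mass to $1$ and write $s=\sin2\pi\bb$, $\be_{ab}=\be_a-\be_b$ and $\rev\be=(\be_N,\dots,\be_1)$. The form factors are
\begin{equation}\label{FF}
\mc F_N[p]=\mc N^N\prod_{a<b}F(\be_{ab})\cdot\mc K_N[p],\qquad
\mc K_N[p]=\sum_{\sg\in\{\pm1\}^N}\prod_a\sg_a\prod_{a<b}\Big(1+\frac{is(\sg_a-\sg_b)}{2\sinh\be_{ab}}\Big)\,p(\be|\sg).
\end{equation}
The function $F$ is recalled in Section \ref{S2}, $\mc N=-i(sF(i\pi))^{-1/2}$, and $p$ selects the operator. In the notation of \cite{Koz}, $\sg_a=(-1)^{\ell_a}$ and $\mc N^N$ is included in $p$. The $N$-particle term of a two-point function is
\[
\mc U_N(r)=\int_{\R^N}\frac{d^N\be}{N!\,(2\pi)^N}\,\mc F_N[p_1](\be)\,\mc F_N[p_2](\rev\be)\prod_{a}e^{-r\cosh\be_a}.
\]
Space-like separations correspond to $r>0$ and time-like ones to $r\in i\R\setminus\{0\}$.

\begin{theorem}\label{T1}
Let $p_1,p_2$ be entire in $\be$, symmetric under simultaneous permutations of $\be$ and $\sg$, and bounded by $C_1^N\prod_ae^{C_2|\be_a|^\kappa}$ for $|\Im\be_a|\le\pi/2$. Then $\mc U_N$ extends continuously to $\Re r\ge0$, $r\neq0$. For every $r_0>0$, uniformly in $\Re r\geq 0$, $|r|\ge r_0$,
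\[
|\mc U_N(r)|\le\exp\Big[-\frac{3\pi^4\bb\bh\,N^2}{2(\ln N)^3}\Big(1+O\Big(\frac{\ln\ln N}{\ln N}\Big)\Big)\Big].
\]
For real $r\ge r_0$ the remainder is $O(1/\ln N)$.
\end{theorem}

The exponent is twice that of \eqref{old}. Holomorphy and symmetry are not used in the proof of \eqref{old}, but they are part of the bootstrap conditions on $p$.

For the other results, let $P_k=\sum_ae^{k\be_a}$ and $Q_k=\sum_a\sg_ae^{k\be_a}$, $k\in\mathbb Z$. Let $\mathscr P$ be the linear span of
\begin{itemize}
\item[(a)] the products of $e^{i\pi\om Q_0}$, $\om\in\mathbb C$, with monomials in the $Q_{2k}$ and the $P_{2k+1}$;
\item[(b)] the functions $(\pm1)^NP_jQ_{2k+1}$ with $j\in\{1,-1\}$.
\end{itemize}
Denote by $O[p]$ the operator at the origin that the bootstrap attaches to $p$. Then $O_\om=O[e^{i\pi\om Q_0}]$ is the exponential field $e^{\nu\varphi}$, normalised to unit vacuum expectation, where $\om=2\bb\nu/\mathsf g$ and $\mathsf g$ is the coupling constant. The field $\varphi$ is a real multiple of $O[iQ_0]$. The remaining functions in (a) give the descendants, and (b) accounts for the conserved currents and the energy-momentum tensor. In particular, $\mathscr P$ contains every example listed in \cite[Section 2.4]{Koz}.

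Let $H$ be the Hamiltonian, $\Pi_E$ its spectral projection on $[0,E]$, and $\Omega$ the vacuum.

\begin{theorem}\label{T2}
For every $p\in\mathscr P$ there are $C,d$ such that $\|\Pi_EO[p]\Pi_E\|\le CE^d$ for $E\ge2$. For $O_\om$ with $0\le\Re\om\le1$, one may take $d=\Re[\om(1-\om)]/(2\bb\bh)$. Moreover, for $0<r\le1$,
\begin{equation}\label{UV}
\sum_{N\ge0}\int_{\R^N}\frac{d^N\be}{N!\,(2\pi)^N}\big|\mc F_N[e^{i\pi\om Q_0}]\big|^2\prod_ae^{-r\cosh\be_a}\le Cr^{-\delta},\qquad
\bb\bh\,\delta=\begin{cases}|\om|^2,&0\le\Re\om\le\frac14,\\ \Re[\om(1-\om)]-\frac18,&\frac14\le\Re\om\le\frac34,\\ |1-\om|^2,&\frac34\le\Re\om\le1.\end{cases}
\end{equation}
\end{theorem}

Changing $\om$ into $\om+1$ multiplies $\mc F_N$ by $(-1)^N$, so this covers all exponentials. For real $\om$, the exponent $d$ is the scaling dimension of the corresponding Liouville field. In the first regime of \eqref{UV}, $\delta=|\nu|^2/2\pi$ is the free field exponent.

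\begin{theorem}\label{T3}
For $p\in\mathscr P$ and $f\in\mc S(\R^2)$, the smeared field $O[p](f)$ maps $\mc D=\bigcap_j\mathrm{Dom}(H^j)$ into itself. Let $\pi_N$ be the projection on $N$-particle states. For all $k$ and $p_1,\dots,p_k\in\mathscr P$, the form factor expansion
\begin{equation}\label{series}
\sum_{N_1,\dots,N_{k-1}\ge0}\big\langle\Omega,\,O[p_1](f_1)\,\pi_{N_1}\,O[p_2](f_2)\cdots\pi_{N_{k-1}}\,O[p_k](f_k)\,\Omega\big\rangle
\end{equation}
converges absolutely and defines a tempered distribution. The fields $O[p]$ satisfy the Wightman axioms, including local commutativity and cyclicity of the vacuum.
\end{theorem}

The proof of \eqref{old} takes absolute values in the sum over $\sg$. For Theorem \ref{T1} we do so only after moving the rapidities into the complex plane, where much less is lost. The positivity of the Fourier transforms that appear there was observed in \cite{Koz}.

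For Theorem \ref{T2} we read the free field representation of \cite{Lu,BrL} as a Gram matrix. Up to explicit factors, this writes $O_\om$ as $W^*e^{\om\mathsf X}W$, with $W$ an isometry and $\mathsf X$ self-adjoint. Both $O_0$ and $O_1$ are the identity, and H\"older's inequality controls the exponentials in between. The passage from energy bounds to local fields uses the ideas of Fredenhagen--Hertel \cite{FH} and Driessler--Summers--Wichmann \cite{DSW}.

\subsection*{Outline of the work}

Section \ref{S2} recalls the form factors and the definition of the operators. Section \ref{S3} proves Theorem \ref{T1} and is not needed afterwards. Section \ref{S4} represents the matrix elements as scalar products. Sections \ref{S5} and \ref{S6} prove Theorems \ref{T2} and \ref{T3}.

Constants $C,c>0$ may depend on $\bb$ and on the operators, but not on $N$, $L$ or $E$. We fix smooth cut-offs $0\le\chi_L\le1$, equal to $1$ on $[-L,L]$ and to $0$ outside $[-L-1,L+1]$, whose derivatives are bounded uniformly in $L$.

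\section{Form factors and operators in the Sinh-Gordon model}\label{S2}

\subsection{The form factors}

The $S$-matrix is $S(\be)=(\sinh\be-is)/(\sinh\be+is)$. Put
\[
\mu(\la)=\frac{2\sinh(\pi\bb\la)\sinh(\pi\bh\la)\sinh(\pi\la/2)}{\la\sinh^2(\pi\la)},\qquad h(\zeta)=\int_\R\mu(\la)e^{i\la\zeta}d\la\quad(|\Im\zeta|<\pi).
\]
The function $\mu$ is even and positive, $\mu(0)=\pi\bb\bh$, and $\mu(\la)\sim e^{-\pi|\la|}/|\la|$ at infinity. The two-particle form factor is $F(\be)=e^{-h(\be-i\pi)}$.

We use the following standard facts \cite[Section 2.2]{Koz}. The function $F$ continues meromorphically. In some strip $-c_0\le\Im\be\le2\pi+c_0$ it is holomorphic, tends to $1$ at both ends, and vanishes only at $0$ and $2i\pi$, to first order. Finally,
\begin{equation}\label{Fid}
F(\be)=S(\be)F(-\be),\qquad\overline{F(\be)}=F(-\bar\be),\qquad F(\be)F(\be+i\pi)=\frac{\sinh\be}{\sinh\be+is}.
\end{equation}
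By the last identity, $\mc F_N[p]=\sum_\sg A(\be|\sg)p(\be|\sg)$ with
\begin{equation}\label{A}
A(\be|\sg)=\mc N^N\prod_a\sg_a\prod_{a<b}F\Big(\be_{ab}+\frac{i\pi}2(\sg_a-\sg_b)\Big)^{\sg_a\sg_b}.
\end{equation}

\begin{lemma}\label{LA}
\begin{itemize}
\item[(i)] $A$ equals $S(\be_a-\be_{a+1})$ times its value with $(\be_a,\sg_a)$ and $(\be_{a+1},\sg_{a+1})$ exchanged. Also $\overline{A(\rev\be|\rev\sg)}=A(\bar\be|-\sg)$.
\item[(ii)] For $-c_0<\Im\be_{ab}<\pi+c_0$, $a<b$, the only singularities of $A$ are simple poles at $\be_{ab}=i\pi$ with $\sg_a=-\sg_b$. If $(\sg_a,\sg_{a+1})=(-,+)$, the residue in $\be_a-\be_{a+1}$ is $i$ times the function $A$ of the other $N-2$ variables.
\item[(iii)] $\mc K_N[1]=0$ for $N\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{Fid} and $\bar{\mc N}=-\mc N$.

For (ii), the zero of $F$ at $0$ cancels the pole of the bracket in \eqref{FF}, which leaves only the pole at $i\pi$. There, the factors of \eqref{A} linking a third variable to $a$ and to $a+1$ are inverse to each other. Since $F(x)\sim x/(isF(i\pi))$ at $0$, the remaining factor $-\mc N^2/F(\be_a-\be_{a+1}-i\pi)$ has residue $i$.

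Part (iii) is immediate for $N=1,2$. In general, $\mc K_N[1]$ is rational in $e^{\be_1}$ and tends to $0$ as $\Re\be_1\to\pm\infty$. By symmetry it has no pole at $\be_1=\be_b$. At $\be_1=\be_2+i\pi$, with $\sg_1=-\sg_2$, the two brackets linking $b$ to $1$ and $2$ have product $1+is\sg_2/\sinh\be_{2b}$, whatever $\sg_b$. The residue is thus a multiple of $\mc K_{N-2}[1]$, and induction concludes.
\end{proof}

\subsection{The operators}

Let $\hh=\bigoplus_n\hh_n$, where $\hh_n$ consists of the functions satisfying
\[
\psi(\dots,\be_{a+1},\be_a,\dots)=S(\be_a-\be_{a+1})\,\psi(\dots,\be_a,\be_{a+1},\dots),\qquad\|\psi\|^2=\int|\psi|^2\,D^n\be<\infty,
\]
with $D^n\be=d^n\be/(n!(2\pi)^n)$. The Hamiltonian multiplies by $\sum_a\cosh\be_a$. The translation $T(x)$ multiplies by $\prod_ae^{i(x_0\cosh\be_a-x_1\sinh\be_a)}$, and boosts shift all rapidities. We give $\mc D$ the topology of the norms $\|(1+H)^j\psi\|$, and write $\mc D_0$ for its finite-particle vectors.

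Set $(\z(\ga)\psi)(\be)=\psi(\ga,\be)$, $\z(g)=\int\frac{d\ga}{2\pi}g(\ga)\z(\ga)$ and $\z^\dagger(g)=\z(\bar g)^*$. On $\hh_n$ both operators have norm at most $\|g\|\sqrt{n+1}$. Let $\mc G$ be the space of functions that are holomorphic for $0<\Im\ga<\pi$, continuous on the closed strip, and decay there faster than any exponential. For $g\in\mc G$ put $g_\pi=g(\cdot+i\pi)$ and
\[
\phi(g)=\z^\dagger(g)+\z(g_\pi).
\]
These operators act continuously on $\mc D$, preserve $\mc D_0$, and are stable as a family under taking adjoints.

By a \emph{form} we mean a sesquilinear form $\langle\psi',O\psi\rangle$ on $\mc D_0$ that is continuous at fixed particle numbers. The bootstrap prescribes
\begin{equation}\label{vac}
\langle\Omega,O\psi\rangle=\int\mc F_n[p]\,\psi\,D^n\be\qquad(\psi\in\hh_n\cap\mc D)
\end{equation}
and obtains the other matrix elements from a reduction formula (\cite[Section 2]{Koz}, Axiom V of \cite{KS1}). That formula states that the kernel of $[\z(\ga),O]$ is the continuation, from $\ga$ to $\ga+i\pi$, of the kernel of $[O,\z^\dagger(\ga)]$. Tested against $g$, it reads (\textit{cf.} \cite{BC1})
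\begin{equation}\label{comm}
\langle\psi',O\phi(g)\psi\rangle=\langle\phi(g)^*\psi',O\psi\rangle\qquad(g\in\mc G).
\end{equation}
We take \eqref{vac} and \eqref{comm} as the definition of the bootstrap operator.

\begin{lemma}\label{Luniq}
At most one form satisfies \eqref{vac} and \eqref{comm}.
\end{lemma}

\begin{proof}
Suppose that the difference of two solutions vanishes whenever $\psi'$ has at most $n$ particles. By \eqref{comm} it also vanishes on the vectors $\z^\dagger(g)\psi'$. Since $\mc G$ contains all translates of $e^{-\ga^2}$, these vectors are total in $\hh_{n+1}\cap\mc D$. The case $n=0$ is \eqref{vac}.
\end{proof}

\section{The large-$N$ bound on two-point functions}\label{S3}

In this section $p$ satisfies the hypotheses of Theorem \ref{T1}, $N\ge2$, and $\mathsf c=\frac32\pi^4\bb\bh$.

\subsection{A bound by a positive quadratic form}

\begin{lemma}\label{Lquad}
For $\be\in\R^N$, put $\varrho(\la)=\sum_ae^{i\la\be_a}$. Then
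\[
\ln|\mc F_N[p](\be)|\le-\frac12\int V_N|\varrho|^2d\la+CN\ln N+C\sum_a|\be_a|^\kappa,\qquad
V_N(\la)=\mu(\la)\sinh^2\!\Big(\frac{\pi\la}2\Big)\frac{3+\operatorname{sech}\pi\la}2\,e^{-|\la|/N}.
\]
\end{lemma}

\begin{proof}
\emph{The kernels.} We call $\tilde w$ the density of the function $\int\tilde w(\la)e^{i\la x}d\la$. For real $x$, let $v(x)=\ln(1+s^2/\sinh^2x)$ and $u=v/4-h$. By \eqref{Fid}, $\ln|F|=h-v/2$, and $\ln|F|$ has density $-\mu\cosh\pi\la$. Hence $v$ and $u$ have the non-negative densities $4\mu\cosh^2(\pi\la/2)$ and $\mu\sinh^2(\pi\la/2)$.

Define $v_N,u_N$ by multiplying these densities by $e^{-|\la|/N}$. This is the convolution with the Poisson kernel of width $1/N$. It turns $\ln(1+x^{-2})$ into $\ln\frac{x^2+(1+1/N)^2}{x^2+N^{-2}}$, and it changes a bounded Lipschitz function by $O(\ln N/N)$. Both $v(x)-\ln(1+x^{-2})$ and $h$ are bounded and Lipschitz. So, with $\ell(x)=\ln(1+(Nx)^{-2})\ge0$,
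\begin{equation}\label{reg}
v=v_N+\ell+O\Big(\frac{\ln N}N\Big),\qquad u=u_N+\frac\ell4+O\Big(\frac{\ln N}N\Big),\qquad\int\ell=\frac{2\pi}N,
\end{equation}
and $u_N(0),v_N(0)=O(\ln N)$.

\emph{Subharmonicity.} Let $R(\zeta)=\mc K_N[p](\zeta)\prod_{a<b}F(i\pi+\zeta_{ab})$. It is holomorphic near $\{|\Im\zeta_a|\le\pi/2\}$. Indeed, the poles of $\mc K_N$ at $\zeta_{ab}=0$ cancel by symmetry, and those at $\zeta_{ab}=\pm i\pi$ meet zeros of $F$. By continuity we may take the $\be_a$ distinct, and then
\begin{equation}\label{FR}
\ln|\mc F_N[p](\be)|=N\ln|\mc N|+\ln|R(\be)|-2\sum_{a<b}u(\be_{ab}).
\end{equation}
For $\tau\in\{\pm1\}^N$, the function $w\mapsto\ln|R(\be+w\tau)|$ is subharmonic on $|\Im w|\le\pi/2$ and bounded above by a polynomial in $|w|$. Therefore
\begin{equation}\label{poisson}
\ln|R(\be)|\le\sum_\pm\int_\R\ln\big|R\big(\be+(x\pm i\pi/2)\tau\big)\big|\,\frac{dx}{2\pi\cosh x}.
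\end{equation}

\emph{The boundary values.} Put $y=\be+x\tau$. In \eqref{poisson}, the modulus of $F(i\pi+\zeta_{ab})$ is $e^{-h(y_{ab})}$ if $\tau_a=\tau_b$, and $e^{(h-v/2)(y_{ab})}$ otherwise. The modulus of the bracket in \eqref{FF} is $1$ if $\sg_a=\sg_b$, and $e^{v(y_{ab})/2}$ otherwise. Each pair thus contributes
\[
\exp\big[\tau_a\tau_b\,u(y_{ab})-\tfrac14\sg_a\sg_b\,v(y_{ab})\big]
\]
to the modulus of the term $\sg$ of $R$. Since $v_N$ is positive definite, $-\sum_{a<b}\sg_a\sg_bv_N(y_{ab})\le Nv_N(0)/2$. By \eqref{reg}, the logarithm under the integral in \eqref{poisson} is at most
\[
\sum_{a<b}\Big[\tau_a\tau_b\,u_N(y_{ab})+\tfrac12\ell(y_{ab})\Big]+CN\ln N+C\sum_a\big(|\be_a|^\kappa+|x|^\kappa\big).
\]

Now average \eqref{poisson} over all $\tau$. For half of them $y_{ab}=\be_{ab}$, and for the others $y_{ab}=\be_{ab}\pm2x$. The average of the square bracket is
\[
\frac12u_N(\be_{ab})-\frac12\int u_N(\be_{ab}+2x)\frac{dx}{\pi\cosh x}+\frac14\ell(\be_{ab})+O\Big(\frac1N\Big).
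\]
Insert this in \eqref{FR}. The terms in $\ell$ add up to $-\ell/4\le0$. Since $\int e^{2i\la x}dx/(\pi\cosh x)=\operatorname{sech}\pi\la$, the terms in $u_N$ add up to minus the function with density $V_N$, summed over $a<b$. Adding the diagonal $a=b$ costs $O(N\ln N)$.
\end{proof}

\subsection{A lower bound on the quadratic form}

\begin{prop}\label{Ppoint}
For $2\le L\le N$ and $\be\in\R^N$, with $n_L=\#\{a:|\be_a|>L\}$,
\begin{equation}\label{point}
\ln|\mc F_N[p](\be)|\le-\frac{\mathsf cN^2}{2L^3}+C\Big(\frac{N^2}{L^4}+N\ln N+\frac{Nn_L}{L^2}+\sum_a|\be_a|^\kappa\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $\Phi(x)=x\chi_L(x)$, with density $\tilde\Phi$. Then $\Phi'=1$ on $[-L,L]$, $|\Phi'|\le CL$ and $|\tilde\Phi|\le CL|\la|^{-3}$. Since $\sum_a\Phi'(\be_a)=\int i\la\tilde\Phi\varrho\,d\la$ and $|\varrho|\le N$,
\[
\int_{-N}^N|\la\tilde\Phi\varrho|\,d\la\ge N-CL(n_L+1).
\]
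For $|\la|\le N$ we have $\la^2/V_N(\la)\le2/(\pi^3\bb\bh)+C(N^{-1}+\la^2+\la^4)$. Moreover $\int\Phi^2=\frac23L^3+O(L^2)$ and $\int(\Phi'^2+\Phi''^2)=O(L^2)$. Plancherel's formula gives
\[
\int_{-N}^N\frac{\la^2|\tilde\Phi|^2}{V_N}\,d\la\le\frac{L^3}{\mathsf c}+CL^2.
\]
Completing the square, we get for every $t>0$
\[
\frac12\int V_N|\varrho|^2d\la\ge t\big(N-CL(n_L+1)\big)-\frac{t^2}2\Big(\frac{L^3}{\mathsf c}+CL^2\Big).
\]
Take $t=\mathsf cN/L^3$ and apply Lemma \ref{Lquad}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

For real $r\ge r_0$, apply \eqref{point} to both form factors with $L=\ln N$. If $|\be_a|>L$ and $N$ is large, then $\frac12r_0\cosh\be_a\ge2CN/L^2$, so the terms in $n_L$ are absorbed. Each integration then contributes a bounded factor, which proves the claim in this case.

Now let $\Re r>0$ and $\Im r\ge0$; the case $\Im r\le0$ is symmetric. For small $\eps>0$, move every contour to $\be-i\eps\tanh\be$, $\be\in\R$. On it,
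\[
\Re\big[r\cosh(\be-i\eps\tanh\be)\big]\ge c\,|r|\,\eps\,(\cosh\be-1).
\]
This provides the continuous extension to $\Re r=0$.

To bound the integrand, put $y_a=\tanh\be_a$ and consider $\ln|\mc F_N[p](\be-wy)|$ on a fixed small half-disc $|w|\le c$, $\Im w\ge0$. By \eqref{A}, it is at most $CN^2+C\sum_a|\be_a|^\kappa$ on the whole half-disc. On the diameter it obeys \eqref{point} with $n_{L-1}$ in place of $n_L$. The arc has harmonic measure $O(\eps)$ at $w=i\eps$, so the latter bound holds at that point up to an additional $C\eps N^2$.

Choose $\eps=(\ln N)^{-4}$ and $L=\ln N+3\ln\ln N$. For $|\be_a|>L-1$ we have $\eps\cosh\be_a\ge cN/\ln N$, which absorbs the terms in $n_{L-1}$. Each integration contributes at most $N^C$, and the theorem follows.\qed

\section{The matrix elements as scalar products}\label{S4}

\subsection{The maps $W$}

Let $\mathfrak F$ be the bosonic Fock space over $L^2(\R,\mu\,d\la)$. Its exponential vectors satisfy $\langle\mc E(k'),\mc E(k)\rangle=e^{\langle k',k\rangle}$. For $|\Im\zeta|<\pi/2$ put $e_\zeta(\la)=e^{-i\la\zeta}$, so that $\langle e_\xi,e_\zeta\rangle=h(\bar\xi-\zeta)$. Given $\psi\in L^2(\R^n)$ of bounded support, a locally bounded weight $q(\be|\sg)$ and a small $\eps>0$, define
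\[
W_\eps[q]\psi=\sum_\sg\int D^n\be\;\psi(\be)\,q(\be|\sg)\,A(\be-i\eps\sg|\sg)\;\mc E\Big(\sum_a\sg_ae_{\zeta_a}\Big),\qquad\zeta_a=\be_a+i\sg_a\Big(\frac\pi2-\eps\Big).
\]

\begin{lemma}\label{Lcrude}
If $\psi$ is supported in $[-L,L]^n$, $L\ge1$, then $W_\eps[q]\psi$ converges in norm as $\eps\to0$ to a vector $W[q]\psi$. Uniformly in $\eps$,
\[
\|W_\eps[q]\psi\|\le(2+L)^{Cn^2}\,\|\psi\|\sup_{\operatorname{supp}\psi}|q|.
\]
\end{lemma}

\begin{proof}
It suffices to treat one $\sg$ at a time. The scalar product of the terms with regulators $\eps'$ and $\eps$ is the integral of $\overline{(q\psi)(\alpha)}\,(q\psi)(\be)$ against a kernel. In this kernel, the factor linking $\alpha_a$ to $\be_b$ is singular only when $\sg_a=\sg_b=\pm$. It then equals $1/F(\pm(\alpha_a-\be_b)+i\eps'')$, where $\eps''=\eps+\eps'$. Two variables $\alpha_a,\alpha_b$, or $\be_a,\be_b$, with equal labels are linked by a factor $F$.

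Write $F(x)=x\cdot F(x)/x$ in all these factors. By Cauchy's determinant formula, the kernel becomes
\[
\Theta(\alpha,\be)\prod_\pm\det_{\sg_a=\sg_b=\pm}\Big[\frac1{\pm(\alpha_a-\be_b)+i\eps''}\Big].
\]
Here $\Theta$ is a product of $O(n^2)$ functions of differences $x$ of the variables. Each is holomorphic in a fixed strip around $\R$, bounded there by $C(1+|x|)$, and continuous in $\eps,\eps'\ge0$.

Multiply $\Theta$ by $\chi_L$ in each variable. Cauchy's estimates, for derivatives of order at most two in each variable, show that the Fourier transform of the product has $L^1$ norm at most $(2+L)^{Cn^2}$. They also show that it depends continuously on $\eps,\eps'\ge0$ in $L^1$. Plane waves act unitarily on $q\psi$. The product of determinants is a sum of at most $n!$ terms, each a tensor product of convolutions with $1/(\pm x+i\eps'')$, up to a permutation of variables. These convolutions have norm $2\pi$ and converge strongly as $\eps''\to0$.

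This proves the bound. It also shows that the scalar product has a limit as $\eps,\eps'\to0$, so the family is Cauchy.
\end{proof}

Let $\mathscr A\supset\mathscr P$ be the algebra generated by all the $P_k$, $Q_k$ and $e^{i\pi\om Q_0}$. For $q\in\mathscr A$ and fixed $n$, the bound of Lemma \ref{Lcrude} is polynomial in the energy. A dyadic decomposition therefore extends $W[q]$, and the convergence $W_\eps[q]\to W[q]$, to $\mc D_0$. The lemma also shows that changing a weight by $O(\eps)$ does not affect the limit. In particular, by Lemma \ref{LA}(i), $W[q]\psi$ depends only on the projection of $\psi$ onto $\hh_n$.

Every $p\in\mathscr A$ has a finite decomposition
\[
p(\rev\alpha+i\pi,\be\,|-\rev\tau,\sg)=\sum_j\overline{q'_j(\alpha|\tau)}\,q_j(\be|\sg),\qquad q_j,q'_j\in\mathscr A.
\]
We define a form by
\begin{equation}\label{defO}
\langle\psi',O[p]\psi\rangle=\sum_j\big\langle W[q_j']\psi',W[q_j]\psi\big\rangle.
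\end{equation}
Use \eqref{A}, Lemma \ref{LA}(i) and $F(\bar\xi+i\pi-\zeta)^{-\tau\sg}=e^{\tau\sg h(\bar\xi-\zeta)}$. They show that the kernel of this form, against $\overline{\psi'(\alpha)}\psi(\be)D^n\alpha D^m\be$, is
\begin{equation}\label{kernel}
\lim_{\eps\to0}\sum_{\varsigma\in\{\pm1\}^{n+m}}(pA)(x-i\eps\varsigma\,|\,\varsigma),\qquad x=(\alpha_n+i\pi,\dots,\alpha_1+i\pi,\be_1,\dots,\be_m).
\end{equation}

\subsection{Identification with the bootstrap operators}

\begin{prop}\label{Pcomm}
For $p\in\mathscr P$, the form \eqref{defO} satisfies \eqref{vac} and \eqref{comm}. Moreover $O[1]=1$, that is, $W[1]$ is an isometry.
\end{prop}

\begin{proof}
Equation \eqref{vac} is the case $n=0$ of \eqref{kernel}. For \eqref{comm} we may take $\psi'\in\hh_n$ and $\psi\in\hh_m$ of bounded support. We first let $p$ be of type (a). Then $p$ is unchanged by the removal of two variables $\ga+i\pi,\ga$ with opposite labels.

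Insert a variable $\ga$, with label $\sg_0$, between the two blocks of a term of \eqref{kernel}, and call the result $G(\ga)$. Integrate $g(\ga+i\eps\sg_0)G(\ga)\,d\ga/2\pi$ along the lines $\R-i\eps\sg_0$ and $\R+i\pi-i\eps\sg_0$. Then sum over the labels, integrate against $\overline{\psi'}\psi$ and let $\eps\to0$. The first line gives $\langle\psi',O\z^\dagger(g)\psi\rangle$ and the second gives $\langle\z^\dagger(\bar g_\pi)\psi',O\psi\rangle$.

Since $G$ grows at most exponentially, the difference of the two line integrals is a sum of residues. By Lemma \ref{LA}(ii), the poles are at $\ga=\alpha_a+i\eps\sg_0$ and $\ga=\be_b+i\pi+i\eps\sg_0$, for those variables whose label is $-\sg_0$. They are simple for almost all $\alpha,\be$.

If $\sg_0=+$, only the poles $\alpha_a+i\eps$ lie between the lines. Bring $\alpha_a$ next to $\ga$ by Lemma \ref{LA}(i) and apply Lemma \ref{LA}(ii). The pole contributes the term of \eqref{kernel} with $\alpha_a$ omitted, multiplied by
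\[
g(\alpha_a)\prod_{k<a}S(\alpha_a-\alpha_k),
\]
up to shifts $O(\eps)$ in the arguments of this prefactor. By Lemma \ref{Lcrude} the shifts do not matter in the limit. By the symmetry of $\psi'$, these poles add up to $\langle\z(\bar g)\psi',O\psi\rangle$.

If $\sg_0=-$, only the poles $\be_b+i\pi-i\eps$ lie between the lines. Each contributes the term with $\be_b$ omitted, multiplied by $-g_\pi(\be_b)\prod_{k<b}S(\be_k-\be_b)$. They add up to $-\langle\psi',O\z(g_\pi)\psi\rangle$. Altogether,
\[
\langle\psi',O\z^\dagger(g)\psi\rangle-\langle\z^\dagger(\bar g_\pi)\psi',O\psi\rangle=\langle\z(\bar g)\psi',O\psi\rangle-\langle\psi',O\z(g_\pi)\psi\rangle,
\]
which is \eqref{comm}. Lemmas \ref{LA}(iii) and \ref{Luniq} now give $O[1]=1$.

For $p$ of type (b), each residue has one additional term, which contains the kernel of $O[(\pm1)^NP_j]$. Since $P_j(\alpha+i\pi,\be)=P_j(\be)-P_j(\alpha)$, the form $O[P_j]$ is the commutator of $O[1]=1$ with $P_j$, and it vanishes. The factor $(-1)^N$ only changes the sign of a kernel. So the additional terms vanish.
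\end{proof}

Let $(J\psi)(\be)=\overline{\psi(\rev\be)}$. From \eqref{kernel} and Lemma \ref{LA}(i),
\begin{equation}\label{sym}
O[p]^*=O[p^*],\quad JO[p]J=O[\tilde p],\qquad p^*(\be|\sg)=\overline{p(\bar\be+i\pi|-\sg)},\quad\tilde p(\be|\sg)=\overline{p(\bar\be|-\sg)}.
\end{equation}
Both operations preserve $\mathscr P$.

\section{The energy bounds}\label{S5}

Fix $E\ge2$ and put $L=\ln2E$. All vectors $\psi,\psi'$ in this section lie in $\Pi_E\hh$, and suprema are taken over configurations of energy at most $E$. Such a configuration has at most $E$ particles and satisfies $\sum_ae^{|\be_a|}\le e^L$. Lemma \ref{Lcrude} gives
\begin{equation}\label{crude}
\|W_\eps[q]\Pi_E\|\le e^{CE^3}\sup|q|.
\end{equation}

\subsection{Annihilation operators}

Let $\chi(\be)=\int\tilde\chi(\la)e^{-i\la\be}d\la$ be real, smooth and compactly supported. Put $k_\chi=\overline{\tilde\chi}/(\mu\cosh(\pi\la/2))$. The function $1/(\mu\cosh^2(\pi\la/2))$ lies between $c$ and $1/(\pi\bb\bh)+C\la^2$, so
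\begin{equation}\label{norm}
c\int\chi^2\le\|k_\chi\|^2\le\frac1{2\pi^2\bb\bh}\int\chi^2+C\int\chi'^2.
\end{equation}
As $\eps\to0$, uniformly in $\be\in\R$,
\[
\sg\big\langle k_\chi,e_{\be+i\sg(\pi/2-\eps)}\big\rangle\longrightarrow\int\tilde\chi(\la)\Big(\sg+\tanh\frac{\pi\la}2\Big)e^{-i\la\be}d\la=\sg\chi(\be)+i\eta(\be),\qquad\eta=\Big(\frac1\pi\ln\coth\frac{|\cdot|}2\Big)*\chi'.
\]
The annihilation operator $\mathsf a$ of $k_\chi$ is closed, and $\mathsf a\,\mc E(k)=\langle k_\chi,k\rangle\mc E(k)$. Hence
\begin{equation}\label{ann}
\mathsf a\,W[q]\psi=W[q\cdot(Q_\chi+iY)]\psi,\qquad Q_\chi=\sum_a\sg_a\chi(\be_a),\quad Y=\sum_a\eta(\be_a).
\end{equation}
Note that $Y$ and the $P_k$ do not depend on $\sg$. They act on $\psi$ as multiplication operators that preserve $\Pi_E\hh$.

\begin{lemma}\label{Lpoly}
If $q$ is a polynomial in the $P_k$ and $Q_k$, then $M_q:=\|W[q]\Pi_E\|\le CE^d$ for some $d$.
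\end{lemma}

\begin{proof}
The $P_k$ are bounded by powers of $E$. By polarisation it remains to treat $q=Q_\chi^j$, where $\chi$ is $\chi_L$ times a fixed non-zero real combination of exponentials. Then $\|k_\chi\|\ge c$, while $\|k_\chi\|$, $\sup|Q_\chi|$ and $\sup|Y|$ are bounded by powers of $E$. Write $Q_\chi=(Q_\chi+iY)-iY$ and expand. By \eqref{ann}, it suffices to bound $\|\mathsf a^l\Psi\|$ for $l\le j$, where $\Psi=W[1]\psi$ and $\|\psi\|=1$.

By Proposition \ref{Pcomm}, $\|\Psi\|=1$. Let $\mathsf n=\mathsf a^*\mathsf a/\|k_\chi\|^2$ be the number operator of the mode $k_\chi$. By \eqref{crude} and \eqref{ann},
\[
\langle\Psi,2^{\mathsf n}\Psi\rangle=\sum_{l\ge0}\frac{\|\mathsf a^l\Psi\|^2}{l!\,\|k_\chi\|^{2l}}\le\exp\big(CE^3+C\sup|Q_\chi+iY|^2\big).
\]
Jensen's inequality now gives
\[
\|\mathsf a^l\Psi\|^2\le\|k_\chi\|^{2l}\langle\Psi,\mathsf n^l\Psi\rangle\le C_l\|k_\chi\|^{2l}\big(1+\ln\langle\Psi,2^{\mathsf n}\Psi\rangle\big)^l,
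\]
which is bounded by a power of $E$.
\end{proof}

\subsection{Interpolation in the exponent: proof of Theorem \ref{T2}}

Take $\chi=\chi_{L+1}$. On $\Pi_E\hh$ we then have $Q_\chi=Q_0$. For $|\be|\le L$ we have $|\eta(\be)|\le Ce^{|\be|-L}$, and so $|Y|\le C$. Let $\mathsf X$ be the self-adjoint operator $i\pi(\mathsf a-\mathsf a^*)$. By \eqref{norm},
\begin{equation}\label{var}
\mathsf v:=\pi^2\|k_\chi\|^2\le\frac{\ln E}{\bb\bh}+C.
\end{equation}

We claim that, for polynomials $q,q'$ as in Lemma \ref{Lpoly} and all $\om\in\mathbb C$,
\begin{equation}\label{key}
\big\langle W[q']\psi',e^{\om\mathsf X}W[q]\psi\big\rangle=e^{\om^2\mathsf v/2}\big\langle W[q'e^{i\pi\bar\om Q_0}]\,e^{-\pi\bar\om Y}\psi',\;W[qe^{i\pi\om Q_0}]\,e^{-\pi\om Y}\psi\big\rangle.
\end{equation}
For imaginary $\om$, the operator $e^{\om\mathsf X}$ is unitary. It equals $e^{\om^2\mathsf v/2}e^{-i\pi\om\mathsf a^*}e^{i\pi\om\mathsf a}$ between exponential vectors. Applying this to the $W_\eps$ and letting $\eps\to0$ gives \eqref{key} in that case.

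By \eqref{crude}, the right side of \eqref{key} is entire in $\om$. Taking $q'=q$ and $\psi'=\psi$, we see that the spectral measure of $\mathsf X$ in the vector $W[q]\psi$ has an entire characteristic function. It therefore has all exponential moments. So the left side is entire as well, and the claim holds.

At $\om=1$, the weight $e^{i\pi Q_0}$ equals $(-1)^n$ on $\hh_n$ and acts unitarily on $\psi$. Hence \eqref{key} gives $\|e^{\mathsf X/2}W[q]\psi\|\le CM_qe^{\mathsf v/4}\|\psi\|$. We also have $\|W[q]\psi\|\le M_q\|\psi\|$. H\"older's inequality for the spectral measure yields
\begin{equation}\label{holder}
\|e^{t\mathsf X/2}W[q]\psi\|\le CM_q\,e^{t\mathsf v/4}\|\psi\|\qquad(0\le t\le1).
\end{equation}

Let $t=\Re\om\in[0,1]$. Apply the Cauchy--Schwarz inequality and \eqref{holder} to the left side of \eqref{key}. Since $|Y|\le C$, we obtain
\[
\big|\big\langle W[q'e^{i\pi\bar\om Q_0}]\psi',W[qe^{i\pi\om Q_0}]\psi\big\rangle\big|\le CM_qM_{q'}\,e^{\mathsf v\Re(\om-\om^2)/2}\,\|\psi'\|\,\|\psi\|.
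\]
By \eqref{defO}, the matrix elements of any $O[p]$, $p\in\mathscr P$, are finite sums of such terms. Here the parity $(-1)^n$ is used to bring $\Re\om$ into $[0,1]$. Lemma \ref{Lpoly} and \eqref{var} now give the energy bound. For $O_\om$ we have $q=q'=1$ and $M_1=1$, which gives the stated value of $d$.

For \eqref{UV}, take $q=q'=1$ and $\psi'=\Omega$ in \eqref{key}. In the vector $W[1]\Omega=\mc E(0)$, the operator $\mathsf X$ is a centred Gaussian variable of variance $\mathsf v$. For $\theta\in[0,1]$, split $e^{\om\mathsf X}=e^{(\om-\theta/2)\mathsf X}e^{\theta\mathsf X/2}$ and use \eqref{holder}:
\[
|\langle\Omega,O_\om\psi\rangle|^2\le C\exp\Big[\mathsf v\Big(-\Re(\om^2)+\frac{(2t-\theta)^2}2+\frac\theta2\Big)\Big]\|\psi\|^2.
\]
Choose $\theta=0$, $2t-\frac12$ or $1$ in the three respective regimes. The inner bracket then equals $\bb\bh\,\delta\ge0$. By \eqref{vac} and \eqref{var}, the integrals of $|\mc F_N|^2$ over the configurations of energy at most $E$ have a sum bounded by $CE^\delta$. Integrating against $re^{-rE}dE$ gives \eqref{UV}.\qed

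\section{The correlation functions and the Wightman axioms}\label{S6}

We now prove Theorem \ref{T3}.

\subsection{Convergence}

Let $O=O[p]$ with $p\in\mathscr P$. By Theorem \ref{T2} and a dyadic decomposition, $(1+H)^{-l}O(1+H)^{-l}$ is bounded for every integer $l>d$. So $O(f)=\int f(x)\,T(x)OT(x)^{-1}d^2x$ is a continuous sesquilinear form on $\mc D$. Move powers of $H$ across it by means of $[H,O(f)]=iO(\partial_0f)$. This shows that $O(f)$ is an operator on $\mc D$, with
\begin{equation}\label{smear}
\|(1+H)^jO(f)\psi\|\le C_j\sum_{n\le j+l}\|\partial_0^nf\|_{L^1}\;\|(1+H)^{j+2l}\psi\|\qquad(j\ge0).
\end{equation}
Since $H\ge N$ on $\hh_N$, we have $\|\pi_N(1+H)^{-M}\|\le(1+N)^{-M}$. Hence, for every $M$, the general term of \eqref{series} is bounded by $\prod_i(1+N_i)^{-M}$ times a product of Schwartz seminorms of the $f_i$ that depends only on $M$ and the $p_i$. The series therefore converges absolutely to $\langle\Omega,O[p_1](f_1)\cdots O[p_k](f_k)\Omega\rangle$. By the nuclear theorem, it converges in $\mc S'(\R^{2k})$.

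The spectral condition and the uniqueness of the vacuum hold by the definition of $\hh$. The domain $\mc D$ is Poincar\'e invariant. The fields are stable under taking adjoints, by \eqref{sym}. The space $\mathscr P$ is spanned by functions that are homogeneous under a common shift of the rapidities, and for those Lorentz covariance is read off from \eqref{kernel}. It remains to prove locality and cyclicity.

\subsection{Local commutativity}

Let $\mc W_\pm=\{\pm x_1>|x_0|\}$. For real $f\in\mc S(\R^2)$ supported in $\mc W_-$, the function $f^+(\ga)=\int f(x)e^{i(x_0\cosh\ga-x_1\sinh\ga)}d^2x$ belongs to $\mc G$. We use the following theorem of Lechner and Buchholz--Lechner (\cite{Le1,BuL}; see also \cite[Section 3]{Le2}).
\begin{quote}
\emph{The operators $\phi(f^+)$ are essentially self-adjoint on the finite-particle vectors. The von Neumann algebra $\mc M$ generated by the unitaries $e^{i\phi(f^+)}$ has commutant $\mc M'=J\mc MJ$.}
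\end{quote}

Let $\mathsf A=O[p_1](f_1)$ with $\operatorname{supp}f_1\subset\mc W_+$, and let $\mathsf A^\dagger=O[p_1^*](\bar f_1)$. For $x\in\mc W_+$, the operator $T(x)^{-1}\phi(g)T(x)$ is again of the form $\phi(g')$ with $g'\in\mc G$. So, by \eqref{comm}, $\mathsf A$ commutes on $\mc D$ with every $\phi(g)$. Consequently
\begin{equation}\label{weak}
\langle\mathsf A^\dagger\psi',Z\psi\rangle=\langle Z^*\psi',\mathsf A\psi\rangle
\end{equation}
for $\psi,\psi'\in\mc D_0$ and every polynomial $Z$ in the $\phi(g)$. The power series of a product of unitaries $e^{i\phi(f^+)}$ converges in norm on $\mc D_0$, because of the bound $\|g\|\sqrt{n+1}$. So \eqref{weak} holds for such products. By continuity it holds for all $Z\in\mc M$ and $\psi,\psi'\in\mc D$.

By \eqref{weak}, the rule $Z\psi\mapsto Z\mathsf A\psi$ defines a closable operator on the span of $\mc M\mc D$, whose adjoint extends $\mathsf A^\dagger$. Its closure $\bar{\mathsf A}$ commutes with the unitaries of $\mc M$. Hence $\mathsf A_n=\bar{\mathsf A}\,\mathbf 1_{[0,n]}(|\bar{\mathsf A}|)$ belongs to $\mc M'$. On $\mc D$ we have $\mathsf A_n\to\mathsf A$ and $\mathsf A_n^*\to\mathsf A^\dagger$ strongly.

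Let $\mathsf B=O[p_2](f_2)$ with $\operatorname{supp}f_2\subset\mc W_-$. By \eqref{sym}, $J\mathsf BJ$ is a field smeared in $\mc W_+$. So $\mathsf B$ satisfies \eqref{weak} for all $Z\in J\mc MJ=\mc M'$. Taking $Z=\mathsf A_n$ and letting $n\to\infty$ gives
\[
\langle\mathsf B^\dagger\psi',\mathsf A\psi\rangle=\langle\mathsf A^\dagger\psi',\mathsf B\psi\rangle,
\]
that is, $[\mathsf A,\mathsf B]=0$ on $\mc D$. Two space-like separated points have neighbourhoods lying in $\mc W_++x$ and $\mc W_-+x$, in some order, for a suitable $x$. A partition of unity and \eqref{smear} give local commutativity in general.

\subsection{Cyclicity of the vacuum}

Let $\mathfrak c$ be the closure of the set of vectors $Z\Omega$, with $Z$ a polynomial in the smeared fields $\varphi(f)$. By the Reeh--Schlieder theorem \cite{SW}, it is enough to use those $Z$ that are smeared in $\mc W_+$. Such a $Z$ commutes with every $\phi(g)$.

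Since $\mc F_1[Q_0]=2\mc N\neq0$, every smooth compactly supported one-particle vector equals $\varphi(f)\Omega$ for some $f$ whose Fourier transform is supported near the mass shell. These vectors approximate $\phi(g)\Omega$ in $\mc D$, so $Z\phi(g)\Omega\in\mathfrak c$. For $\psi\in\mc D\cap\mathfrak c^\perp$ we then have
\[
\langle\phi(g)^*\psi,Z\Omega\rangle=\langle\psi,Z\phi(g)\Omega\rangle=0.
\]
Thus $\mc D\cap\mathfrak c^\perp$ is stable under the $\phi(g)$. It is therefore orthogonal to all the vectors $\phi(g_1)\cdots\phi(g_n)\Omega$, which are total in $\hh$, and so it is $\{0\}$. It is also dense in $\mathfrak c^\perp$, because $\mathfrak c$ is invariant under translations. Hence $\mathfrak c=\hh$.\qed

\section{Conclusion}

At every coupling, the Sinh-Gordon bootstrap defines a Wightman theory containing the field, its exponentials, their descendants and the conserved currents. No convergence hypothesis is needed. The expansions are summed by intermediate particle numbers, as in \eqref{series}; we make no claim about finer decompositions of their terms.

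Two questions remain open. First, Theorems \ref{T2} and \ref{T3} concern the class $\mathscr P$, and they do not address other possible solutions of the equations for $p$, which have not been classified. Second, we have not proved lower bounds matching Theorem \ref{T1} or the exponents of Theorem \ref{T2}, although we expect them to be optimal for generic exponential fields.

\end{document}
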